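\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,sectsty,hyperref}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label=(\arabic*)}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}
\sectionfont{\centering\scshape\normalsize}
\subsectionfont{\bfseries\normalsize}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cind}{c-ind}
\newcommand{\Mpc}{\Mp^c}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\fk}{\mathfrak k}
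\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\hb}{\hbar}

\begin{document}

\begin{center}\large\scshape
Geometric quantization and an index theorem for $p$-adic symplectic manifolds
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct a quantization of compact symplectic manifolds over a $p$-adic field. It uses no polarization, and for small values of Planck's constant it is exactly functorial under non-linear symplectomorphisms. For an action of a compact $p$-adic Lie group we compute the character of the resulting representation at every element. This gives exact $p$-adic forms of the formulas of Atiyah--Bott, Kirillov and Berline--Vergne, with Weil indices as local terms. We also prove that quantization commutes with reduction. Elliptic coadjoint orbits yield supercuspidal representations, and in this case the theory accounts geometrically for the presence of double covers and Weil indices in the construction of Fintzen--Kaletha. There is no tameness hypothesis and no condition on $p$.
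\end{abstract}

\tableofcontents

\section{Introduction}

Fintzen and Kaletha \cite{FK} have shown that Yu's construction \cite{Yu} of supercuspidal representations takes a natural form when its input is a genuine representation of a double cover and the Weil representation is normalized by Weil indices. Their model was Duflo's construction \cite{Du} for real Lie groups. Over the real numbers, double covers and Weil indices are not special to coadjoint orbits. They are features of geometric quantization, a theory that applies to general symplectic manifolds and whose characters and multiplicities are computed by index theorems. In this paper we build the corresponding theory over $p$-adic fields and prove its index theorems.

\subsection{A brief summary of the result}

Let $F$ be a finite extension of $\mathbb Q_p$, where $p=2$ is allowed. Fix an additive character $\psi$ of $F$, and for $\hb\in F^\times$ put $\psi_\hb(t)=\psi(t/\hb)$. A symplectic $F$-analytic manifold $(M,\eta)$ of dimension $2n$ carries the measure $d_\hb x=|(\eta/\hb)^n/n!|$, and we write $\vol_\hb$ for the associated volume.

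Let $K$ be a compact $F$-analytic group with Lie algebra $\fk$. A \emph{quantizable $K$-space} is a compact symplectic $K$-manifold equipped with two equivariant structures: a principal $F$-bundle with a connection of curvature $-\eta$, and a metaplectic ($\Mpc$) structure. The first determines a moment map $\mu:M\to\fk^*$, and every moment map arises in this way. The second always exists after $K$ is replaced by an open subgroup. See \S\ref{sub:manifolds} for details.

\begin{thm}[Imprecise version of Theorems \ref{thm:W} and \ref{thm:Q}]
For all sufficiently small $\hb$, a quantizable $K$-space $M$ determines a smooth unitary representation $Q_\hb(M)$ of $K$ of dimension $\vol_\hb(M)$. The construction is functorial for all analytic isomorphisms. It takes disjoint unions to direct sums and products to tensor products. For affine symplectic transformations it gives back the Heisenberg--Weil representation.
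\end{thm}

Our central result is the index theorem for $Q_\hb(M)$. We write $\Theta_\hb$ for the character of the Weil representation. Its value at a lift of a symplectic transformation $k$ without eigenvalue $1$ is a Weil index times $|\det(k-1)|^{-1/2}$.

\begin{thm}[Imprecise version of Theorems \ref{thm:local} and \ref{thm:index}]
For all sufficiently small $\hb$ the following hold.
\begin{enumerate}
\item At every element of $K$, the character of $Q_\hb(M)$ is a finite sum of explicit oscillatory integrals, whose phases do not depend on $\hb$.
\item Let $s\in K$ have a clean fixed locus $M^s$. For $Y$ in a neighborhood of $0$ in $\fk^s$ that does not depend on $\hb$, we have
\[ \tr\big(s\exp Y\,|\,Q_\hb(M)\big)=\int_{M^s}\psi_\hb\big(\sigma_s(x)+\langle\mu(x),Y\rangle\big)\,\Theta_\hb(R_s(x))\,d_\hb x. \]
Here $\sigma_s(x)\in F$ is the action of $s$ on the fiber of the $F$-bundle, and $R_s(x)$ is its metaplectic action on the normal space of $M^s$.
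\end{enumerate}
\end{thm}

For isolated fixed points, (2) has the shape of the Atiyah--Bott formula. For $s=1$ it is Kirillov's formula for an arbitrary Hamiltonian space. There is no error term and no Todd class, and the zeros of the vector field of $Y$ may be arbitrarily degenerate.

\begin{thm}[Imprecise version of Theorem \ref{thm:reduction} and Corollary \ref{cor:RR}]
If $K$ acts freely on $\mu^{-1}(0)$, then for all sufficiently small $\hb$ we have
\[ Q_\hb(M)^K\cong Q_\hb(\mu^{-1}(0)/K), \]
equivariantly for any compact group of symmetries in which $K$ is normal. If $0$ is only a regular value of $\mu$, then $\dim Q_\hb(M)^K$ is given by an orbifold Riemann--Roch formula. It is a polynomial in $|\hb|^{-1}$ on each square class of $\hb$.
\end{thm}

In Theorem \ref{thm:sc} we apply these results to a regular elliptic coadjoint orbit $G(F)/S(F)$ of a semi-simple group. Metaplectic structures on the orbit correspond to genuine characters of a double cover of $S(F)$. The quantization is an irreducible supercuspidal representation, and its character at an elliptic element is a sum over fixed points.

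We should be clear about the limits of these results. All of them require $\hb$ to lie below a bound that depends on $M$, and we do not make this bound explicit. Some bound is necessary, since $\vol_\hb(M)$ is not an integer for large $\hb$. For coadjoint orbits, small $\hb$ means large depth. Thus we do not recover the results of \cite{FK}, which hold in every positive depth for tame data, and we prove nothing about $L$-parameters. In exchange, $M$ need not be homogeneous or algebraic, and $K$ need not come from a reductive group.

\subsection{Motivation and earlier work}

The constructions of Adler \cite{Ad} and Yu \cite{Yu} quantize a coadjoint orbit by attaching a Heisenberg representation to one small piece of it and inducing. The difficulty is to let the stabilizer act coherently on that representation. It was resolved by the sign character of \cite{FKS}, and then conceptually in \cite{FK} by means of the double covers of \cite{Ka}. These methods depend on homogeneity and on the Moy--Prasad filtration. The spaces that govern restrictions, tensor products and multiplicities are products and symplectic reductions of orbits, and they have neither feature. This is the reason to look for a general theory.

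Over $\mathbb R$, the models for our theorems are the formulas of Atiyah--Bott \cite{AB}, Berline--Vergne \cite{BV} and Kawasaki \cite{Kw}, and the theorem on reduction of Guillemin--Sternberg \cite{GS} and Meinrenken \cite{Me}. The use of $\Mpc$-structures follows \cite{RR}.

Over $F$, Howe \cite{Ho2} established the orbit method for small compact groups. Maktouf \cite{Ma} proved descent formulas for the character of the Weil representation and for certain representations attached to coadjoint orbits. The character $\Theta_\hb$ goes back to Howe \cite{Ho1}, and Thomas \cite{Th} computed it, together with the Weyl transform, in terms of Weil indices. The $p$-adic Weyl calculus is developed in \cite{Ha} and \cite{GJ}, and $p$-adic stationary phase in \cite{He}. A functorial quantization of linear symplectic spaces over finite fields is given in \cite{GH}. Crespo and Pelayo \cite{CP1,CP2} study Darboux coordinates and Hamiltonian actions on $p$-adic manifolds. We are not aware of an earlier index theorem or reduction theorem for general $p$-adic symplectic manifolds.

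\subsection{The $p$-adic setting vs.\ the real setting}

In Darboux coordinates, $M$ is a compact open subset of a symplectic vector space $V$. A ball $B$ of radius $\delta\gg|\hb|^{1/2}$ cuts out a finite-dimensional subspace $\cH(B)$ of the Heisenberg representation. If moreover $\delta\ll|\hb|^{1/3}$, then $\psi_\hb$ cannot see the cubic terms of a generating function on $B$. A symplectomorphism should therefore act on $\cH(B)$ as its affine approximation does in the Weil representation.

The idea of gluing the quantizations of tangent spaces is familiar from \cite{Fe}. Over $\mathbb R$ the balls overlap and the cubic terms are only small, so that quantized symplectomorphisms compose correctly only to leading order, see \cite{Ze}. Over $F$ the balls are disjoint and $\psi_\hb$ is locally constant. We show that the recipe is then independent of all choices, and that every error term in the trace vanishes.

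\subsection{The structure of this paper}

In \S\ref{sec:symp} we compute the trace of an affine transformation on a ball. This is Proposition \ref{pro:affine}, on which everything else rests. In \S\ref{sec:W} we use it to construct $Q_\hb(M)$. The index theorem is proved in \S\ref{sec:char}, and the reduction theorem in \S\ref{sec:red}. Supercuspidal representations are treated in \S\ref{sec:sc}. Appendix \ref{app} states the standard facts about the Weil representation and local normal forms that we use.

\section{Symplectic theory}\label{sec:symp}

We use the normalized absolute value on $F$. We assume that $\psi$ is trivial on the ring of integers and on no larger fractional ideal. Put $h=|\hb|$, so that $\psi_\hb(t)=1$ when $|t|\le h$.

A statement holds \emph{for small $\hb$} if it holds whenever $h$ is below a bound depending only on the geometric data at hand. The same data determine the constants denoted by $C$ and those implied by $O(\cdot)$. These constants never depend on $\hb$.

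\subsection{Cells}

Let $(V,\eta)$ be a symplectic $F$-vector space with a symplectic basis and the associated maximum norm. For $\delta\in|F^\times|$, let $\Lambda_\delta$ be the closed ball of radius $\delta$ about $0$. Its dual with respect to $\psi_\hb\circ\eta$ is $\Lambda_{h/\delta}$, and $d_\hb x$ is the self-dual measure. In a decomposition $V=V_1\oplus V_2$, the summands are always orthogonal and spanned by basis vectors, and we write $v=v_1+v_2$.

The Heisenberg group $H(V)=V\times F$ has the law
\[ (v,t)(w,u)=(v+w,\ t+u+\tfrac12\eta(v,w)). \]
Let $\Mpc(V)$ be the pushout of the metaplectic double cover $\Mp(V)$ along $\{\pm1\}\to\mathrm U(1)$, where $\mathrm U(1)$ has the \emph{discrete} topology. Let $J(V)=H(V)\rtimes\Mpc(V)$. For $j=(w,t)R$ we call $R$ the \emph{metaplectic part} of $j$, and its image $k\in\Sp(V)$ the \emph{linear part}. The element $j$ acts on $V$ by $x\mapsto w+kx$.

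Let $\omega$ be the Heisenberg--Weil representation of $J(V)$ with central character $\psi_\hb$, acting on its space $\cH$ of smooth vectors. Put $\rho(v)=\omega(v,0)$. For $b\in C_c^\infty(V)$ define
\[ \Op(b)=\int_V\hat b(w)\rho(w)\,d_\hb w,\qquad\text{where}\quad b(x)=\int_V\hat b(w)\psi_\hb(\eta(w,x))\,d_\hb w. \]
The properties of $\Op$ are recalled in Fact \ref{fct:weil}.

\begin{dfn}
A \emph{cell} is a ball in $V$ whose radius $\delta$ satisfies $h^{9/20}\le\delta\le h^{7/20}$. A \emph{standard} cell is one whose radius is the largest element of $|F^\times|$ not exceeding $h^{2/5}$.
\end{dfn}

For small $\hb$, the character $\psi_\hb$ is trivial on all quantities that are $O(\delta^3)$ or $O(h^2/\delta^2)$. In particular, $\rho$ restricts to a representation of the abelian group $\Lambda_{h/\delta}$. For a cell $B=y+\Lambda_\delta$ we have
\begin{equation}\label{eq:proj}
\Op(1_B)=\frac{1}{\vol(\Lambda_{h/\delta})}\int_{\Lambda_{h/\delta}}\psi_\hb(\eta(u,y))\,\rho(-u)\,du.
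\end{equation}
This is the orthogonal projection onto an eigenspace of $\Lambda_{h/\delta}$. The cells of radius $\delta$ correspond bijectively to the characters of that group.

It follows that for any finite union $U$ of cells, $\Pi_U:=\Op(1_U)$ is an orthogonal projection. Its image $\cH(U)$ has dimension $\vol_\hb(U)$, and disjoint sets give orthogonal subspaces. Any fixed compact open set is a union of cells for small $\hb$.

\subsection{Canonical transformations}

The group $J(V)$ acts on the manifold $H(V)$ by left translations and automorphisms. This action preserves the form $\alpha=dt-\frac12\eta(x,dx)$.

\begin{dfn}
A \emph{canonical transformation} $g:U\to U'$ between compact open subsets of $V$ consists of
\begin{enumerate}
\item an analytic symplectic bijection $x\mapsto gx$,
\item an analytic function $\sigma_g:U\to F$ such that $(x,t)\mapsto(gx,t+\sigma_g(x))$ preserves $\alpha$,
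\item a continuous lift $R_g:U\to\Mpc(V)$ of the derivative $x\mapsto d_xg$.
\end{enumerate}
A \emph{compact family} of these is one that is indexed by a compact analytic manifold, with (1) and (2) jointly analytic and (3) jointly continuous.
\end{dfn}

Canonical transformations compose in the evident way, and every element of $J(V)$ restricts to one. The \emph{affine approximation} of $g$ at $x$ is
\[ j_x(g)=(gx,\sigma_g(x))\cdot R_g(x)\cdot(x,0)^{-1}\in J(V). \]
The definition gives $j_x(j)=j$ for $j\in J(V)$, and the chain rule
\begin{equation}\label{eq:chain}
j_x(g_1g_2)=j_{g_2x}(g_1)\,j_x(g_2).
\end{equation}

Define the \emph{midpoint map} and the \emph{action function} of $g$ by
\[ m_g(x)=\tfrac12(x+gx),\qquad A_g(x)=\sigma_g(x)+\tfrac12\eta(gx,x). \]
Condition (2) says that $d\sigma_g=\frac12\eta(gx,d(gx))-\frac12\eta(x,dx)$. Therefore
\begin{equation}\label{eq:dA}
dA_g=\eta(gx-x,\,dm_g).
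\end{equation}
If $j=j_x(g)$, then $A_j(x)=A_g(x)$.

\subsection{The trace of an affine transformation}

If the linear part of $j\in J(V)$ has no eigenvalue $1$, then $j$ has a unique fixed point $x\in V$. In that case we put $\sigma(j)=\sigma_j(x)$. The following lemma is a form of known results, see \cite{Ho1} and \cite{Th}.

\begin{lem}\label{lem:theta}
\begin{enumerate}
\item Let $R\in\Mpc(V)$ have no eigenvalue $1$ on $V$. There is a number $\Theta_\hb(R)$ such that for all $j$ with metaplectic part $R$ and all $\varphi\in C_c^\infty(V)$,
\[ \tr\int_V\varphi(w)\,\omega(j\cdot(w,0))\,dw=\Theta_\hb(R)\int_V\varphi(w)\,\psi_\hb\big(\sigma(j\cdot(w,0))\big)\,dw. \]
The function $\Theta_\hb$ is locally constant, invariant under conjugation, and multiplicative for orthogonal sums. It depends only on the class of $\hb$ in the finite group $F^\times/F^{\times,2}$.
\item Let $\iota\in\Mpc(V)$ lift $-1$, and put $\iota_z=(z,0)\,\iota\,(z,0)^{-1}$. Then $\Theta_\hb(\iota)\ne0$ and
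\[ \Op(b)=\Theta_\hb(\iota)^{-1}\int_Vb(z)\,\omega(\iota_z)\,d_\hb z. \]
\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $j\cdot(w,0)=(x,\sigma)R(x,0)^{-1}$, where $x$ is the fixed point of this element and $\sigma=\sigma(j\cdot(w,0))$. The map $w\mapsto x$ is an affine isomorphism. It is therefore enough to show that the distribution
\[ \varphi\mapsto\tr\int_V\varphi(x)\,\rho(x)\omega(R)\rho(x)^{-1}\,dx \]
is a multiple of Haar measure. Conjugation by $\rho(y)$ shows that it is invariant under translations, so this holds.

For fixed $\hb$ and $\varphi$, the trace and the integral in the statement are both locally constant in $j$, and we can choose $\varphi$ so that the integral is non-zero. Hence $\Theta_\hb$ is locally constant. Invariance is clear, and the last two claims follow from Fact \ref{fct:weil}(2,3).

(2) We have $\omega(\iota_z)\rho(w)=\psi_\hb(\eta(w,z))\,\omega(\iota_{z-w/2})$. Let $T=\int b(z)\omega(\iota_z)\,d_\hb z$. By (1),
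\[ \tr(T\rho(w))=\Theta_\hb(\iota)\int_Vb(z)\psi_\hb(\eta(w,z))\,d_\hb z=\Theta_\hb(\iota)\tr(\Op(b)\rho(w)) \]
for all $w$. Fact \ref{fct:weil}(1) gives $T=\Theta_\hb(\iota)\Op(b)$. It also shows that $T\ne0$ when $b\neq 0$, since $\omega(\iota_z)=\rho(2z)\omega(\iota)$.
\end{proof}

Now fix a decomposition $V=V_1\oplus V_2$, in which either summand may be zero. Let $e$ act by $1$ on $V_1$ and by $-1$ on $V_2$, and let $\iota\in\Mpc(V_1)$ lift $-1$. For a canonical transformation $g$ put
\[ \Phi_g(a)=\big(m_g(a)_1,\ (ga-a)_2\big)\in V_1\times V_2. \]
The derivative of $\Phi_g$ at $a$ is invertible if and only if $d_ag+e$ is. Where $\Phi_g$ is invertible, we write $a_g(z)=\Phi_g^{-1}(z,0)$ for $z\in V_1$.

If $R\in\Mpc(V)$ has image $k$ and $k+e$ is invertible, then $R\iota$ has no eigenvalue $1$. We put
\[ \lambda_\hb(R)=\Theta_\hb(R\iota)/\Theta_\hb(\iota), \]
where the numerator is taken on $V$ and the denominator on $V_1$. This function is locally constant, uniformly in $\hb$. If $R\in\Mpc(V_2)$, then $\lambda_\hb(R)$ equals $\Theta_\hb(R)$, taken on $V_2$. In particular $\lambda_\hb(1)=1$ when $V_2=0$.

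\begin{pro}\label{pro:affine}
Let $R$ range over a compact set on which $k+e$ is invertible. For small $\hb$, all $j\in J(V)$ with metaplectic part $R$, and all cells $B$, we have
\[ \tr(\omega(j)\Pi_B)=\lambda_\hb(R)\int_{V_1}\psi_\hb\big(A_j(a_j(z))\big)\,1_B\big(m_j(a_j(z))\big)\,d_\hb z. \]
\end{pro}
\begin{proof}
Write $B=B_1\times B_2$, let $\delta$ be its radius, and choose $c\in B_2$. Then $\Pi_B=\Pi_{B_1}\otimes\Pi_{B_2}$. Expand the first factor by Lemma \ref{lem:theta}(2) and the second by \eqref{eq:proj}. Lemma \ref{lem:theta}(1) then shows that the trace equals $\lambda_\hb(R)$ times the integral over $z\in B_1$ of the average over $u\in V_2\cap\Lambda_{h/\delta}$ of
\[ \psi_\hb\big(f(z,u)+\eta(u,c)\big),\qquad\text{where}\quad f(z,u)=\sigma\big(j\cdot\iota_z\cdot(-u,0)\big). \]

We compute $f$. Let $y$ be the fixed point of $j\cdot\iota_z\cdot(-u,0)$, and let $a=\iota_z(y-u)$. Then $ja=y$, $a_1=2z-y_1$ and $a_2=y_2-u$. In other words, $\Phi_j(a)=(z,u)$. The three factors contribute to $f$ the terms $\sigma_j(a)$, $\frac12\eta(y_1,a_1)$ and $-\frac12\eta(u,y_2)$. Adding them gives
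\[ f(z,u)=A_j(a)-\eta(u,m_j(a)_2). \]

Keep $z$ fixed. By \eqref{eq:dA} we have $dA_j=\eta(u,d(m_j)_2)$, so that $df=-\eta(du,m_j(a)_2)$. Since $f$ is quadratic in $u$, this gives
\[ f(z,u)=A_j(a_j(z))-\eta\big(u,m_j(a_j(z))_2\big)+O(|u|^2), \]
with a constant that depends only on $k$. The last term is killed by $\psi_\hb$. The average over $u$ is therefore $\psi_\hb(A_j(a_j(z)))$ if $m_j(a_j(z))_2\in B_2$, and zero otherwise.
\end{proof}

\begin{rem}\label{rem:thomas}
Taking $V_1=0$ gives $\tr(\omega(R)\Pi_B)=\Theta_\hb(R)$ for cells $B$ containing $0$. Fix a square class and let $\hb$ tend to $0$ in it. By Fact \ref{fct:weil}(3) this amounts to letting $B$ exhaust $V$, so $\Theta_\hb$ is the character of the Weil representation. For $R\in\Mp(V)$ it equals a Weil index times $|\det(k-1)|^{-1/2}$, and \cite{Th} identifies this Weil index. We will not need its value.
\end{rem}

\section{The non-linear Weil representation}\label{sec:W}

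\subsection{Quantization of canonical transformations}

\begin{thm}\label{thm:W}
Let $g:U\to U'$ range over a compact family of canonical transformations. For small $\hb$, there is a unique linear map $W(g):\cH(U)\to\cH$ such that
\begin{equation}\label{eq:W}
W(g)=\omega(j_x(g))\quad\text{on }\cH(B),\qquad\text{for all cells }B\subset U\text{ and all }x\in B.
\end{equation}
It has the following properties, again for small $\hb$.
\begin{enumerate}
\item $W(g)$ is a unitary isomorphism $\cH(U)\to\cH(U')$. It maps $\cH(B)$ onto $\cH(gB)$ for every standard cell $B$.
\item $W(g_1g_2)=W(g_1)W(g_2)$ when $g_1$ and $g_2$ range over compact families.
\item If $g$ is the restriction of $j\in J(V)$, then $W(g)$ is the restriction of $\omega(j)$.
\end{enumerate}
\end{thm}
\begin{proof}
\underline{Proof of uniqueness:} The space $\cH(U)$ is the sum of the spaces $\cH(B)$.

\underline{Proof of existence:} Let $B\subset U$ be a cell of radius $\delta$, let $x\in B$, and put $g'=j_x(g)^{-1}\circ g$. Then $g'x=x$, $d_xg'=1$, $R_{g'}(x)=1$ and $A_{g'}(x)=0$. By \eqref{eq:dA}, the Taylor series of $A_{g'}$ at $x$ begins in degree three. Taylor coefficients are bounded uniformly in a compact family, so for $a\in B$ we get
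\[ g'a-a=O(\delta^2),\qquad d_ag'-1=O(\delta),\qquad A_{g'}(a)=O(\delta^3). \]
In particular, $g'$ is an isometry of $B$ onto itself. Hence
\begin{equation}\label{eq:image}
gB=j_x(g)B.
\end{equation}

Now let $y\in B$ and put $j=j_x(g)^{-1}j_y(g)=j_y(g')$. We claim that $\omega(j)$ is the identity on $\cH(B)$. The maps $j$ and $g'$ agree to first order at $y$. Thus the linear part of $j$ is $1+O(\delta)$, and $ja-a=O(\delta^2)$ on $B$. It follows that $m_j$ maps $B$ onto itself. By \eqref{eq:dA}, the first derivative of the quadratic function $A_j$ at $y$ is $O(\delta^2)$ and its second derivative is $O(\delta)$. Since $A_j(y)=A_{g'}(y)$, we obtain $A_j=O(\delta^3)$ on $B$.

The metaplectic part of $j$ is $R_g(x)^{-1}R_g(y)$, which tends to $1$ uniformly as $\hb\to0$. We apply Proposition \ref{pro:affine} with $V_2=0$. The factor $\lambda_\hb$ equals $1$, and so does the integrand on $B$. Therefore
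\[ \tr(\omega(j)\Pi_B)=\vol_\hb(B)=\dim\cH(B). \]
Since $\omega(j)$ is unitary, this proves the claim.

We have shown that the restriction of $\omega(j_x(g))$ to $\cH(B)$ does not depend on $x\in B$. If $B'\subset B$ is a smaller cell, then we can take $x\in B'$, so the restrictions for $B$ and $B'$ are compatible. This defines $W(g)$.

\underline{Proof of the properties:} Let $B$ be a standard cell of radius $\delta$. By \eqref{eq:image}, the set $gB$ is a union of cells of radius $\delta/C$ and is contained in a cell of radius $C\delta$. Fact \ref{fct:weil}(1) shows that $\omega(j_x(g))$ maps $\cH(B)$ unitarily onto $\cH(gB)$. The sets $gB$ partition $U'$, and (1) follows.

For (2), we apply \eqref{eq:W} for $g_2$ to $B$, and for $g_1$ to a cell containing $g_2B$. The claim then follows from \eqref{eq:chain}. Part (3) is immediate.
\end{proof}

\subsection{Quantization of manifolds}\label{sub:manifolds}

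Let $K$ be a compact $F$-analytic group. It is allowed to be finite.

\begin{dfn}
A \emph{quantizable $K$-space} is a compact $F$-analytic symplectic manifold $(M,\eta)$, of the same dimension as $V$, together with an analytic symplectic action of $K$ and
\begin{enumerate}[(a)]
\item a $K$-equivariant analytic principal $F$-bundle $\cP\to M$, with an invariant connection form $\alpha$ such that $d\alpha=-\eta$,
\item a $K$-equivariant topological principal $\Mpc(V)$-bundle $\cM\to M$ that lifts the bundle of symplectic frames.
\end{enumerate}
For $Y\in\fk$, let $Y_M$ and $Y_\cP$ be the associated vector fields. The \emph{moment map} $\mu:M\to\fk^*$ is defined by $\langle\mu,Y\rangle=\mu_Y:=\alpha(Y_\cP)$.
\end{dfn}

The map $\mu$ is equivariant and satisfies $d\mu_Y=\eta(Y_M,-)$. Unlike in the real case, there is no integrality condition on $\eta$.

\begin{lem}
Let $K$ act on a compact symplectic manifold $M$ with an equivariant moment map $\mu$. Then $\mu$ arises from a structure (a). A structure (b) exists for some open subgroup of $K$.
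\end{lem}
\begin{proof}
The manifold $M$ is a disjoint union of Darboux balls, so $M\times F$ has a connection form $\alpha$ with $d\alpha=-\eta$. Lift $Y_M$ to the $F$-invariant vector field on which $\alpha$ takes the value $\mu_Y$. These lifts preserve $\alpha$ and form an action of $\fk$. Since $M$ is compact, they integrate to an action of an open normal subgroup $K_0$.

The pull-back of this bundle under $g\in K$ depends only on the coset $K_0g$, up to canonical isomorphism. The Baer sum of these pull-backs over all cosets is $K$-equivariant. Its curvature is $-m\eta$ and its moment map is $m\mu$, where $m=[K:K_0]$. Pushing out along multiplication by $1/m$ gives (a).

For (b), trivialize the frame bundle. Then lift the derivatives of elements close to $1$ by a splitting of $\Mp(V)$ over an open subgroup of $\Sp(V)$.
\end{proof}

A \emph{chart} on a compact open subset of $M$ consists of a symplectic open embedding into $V$, an identification of $(\cP,\alpha)$ with the pull-back of $(H(V),\alpha)$, and an identification of $\cM$ with the pull-back of $V\times\Mpc(V)$. Charts exist locally by Fact \ref{fct:darboux}. We can translate a chart by an element of $H(V)$, so finitely many charts with disjoint domains can be combined into one. Hence every chart extends to a chart on all of $M$.

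Two charts differ by a canonical transformation. In a chart on $M$, the action of $K$ is a compact family of canonical transformations.

\begin{thm}\label{thm:Q}
Let $M$ be a quantizable $K$-space. Choose a chart on $M$ with image $U$, and put $Q_\hb(M)=\cH(U)$. The following hold for small $\hb$.
\begin{enumerate}
\item The map $g\mapsto W(g)$ is a smooth unitary representation of $K$ on $Q_\hb(M)$, of dimension $\vol_\hb(M)$.
\item An isomorphism $\phi:M\to M'$ of quantizable $K$-spaces with chosen charts induces a unitary $K$-isomorphism $Q_\hb(\phi)$, and $Q_\hb(\phi\phi')=Q_\hb(\phi)Q_\hb(\phi')$. In particular, any two charts on $M$ give canonically isomorphic representations.
\item A compact open subset $M_1\subset M$ defines a subspace $Q_\hb(M_1)$, with projection $\Pi_{M_1}$, and $W(g)Q_\hb(M_1)=Q_\hb(gM_1)$. Disjoint unions give orthogonal direct sums.
\item $Q_\hb(M\times M')=Q_\hb(M)\otimes Q_\hb(M')$.
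\end{enumerate}
\end{thm}
\begin{proof}
Parts (1)--(3) follow from Theorem \ref{thm:W}, except for smoothness. To see smoothness, fix $\hb$ and choose a point $x$ in each of the finitely many standard cells $B\subset U$. The map $g\mapsto j_x(g)$ is continuous, and $J(V)$ acts smoothly. So $W(g)$ is the identity on the finite-dimensional space $\cH(B)$ for $g$ close to $1$. Part (4) follows from \eqref{eq:W} and Fact \ref{fct:weil}(2).
\end{proof}

\section{The character formula}\label{sec:char}

Let $M$ be a quantizable $K$-space. Let $g\in K$ and let $B$ be a standard cell. By Theorem \ref{thm:W}(1),
\begin{equation}\label{eq:vanish}
\tr(W(g)\Pi_B)=0\qquad\text{if }gB\cap B=\varnothing.
\end{equation}
Thus, for $g$ close to a given element $s$, only a neighborhood of the fixed locus $M^s$ contributes to the character.

\subsection{Arbitrary elements}

Let $s\in K$ and $x_0\in M^s$. Choose a chart around $x_0$ in which $x_0=0$, and a decomposition $V=V_1\oplus V_2$ such that $d_0s+e$ is invertible. This is always possible. Indeed, the generalized $1$-eigenspace of $d_0s$ is symplectic, and after a linear change of chart we can take it as $V_1$.

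By the inverse function theorem there are a ball $D$ about $0$ and a compact open neighborhood $K'$ of $s$ with the following property. For $g\in K'$, the map $\Phi_g$ is a uniformly bi-Lipschitz analytic embedding of $D$, whose image contains $D_0\times\{0\}$ for a fixed ball $D_0\subset V_1$ about $0$. Thus $a_g(z)\in D$ is defined for $z\in D_0$. We shrink these sets so that $\lambda_\hb(R_g(x))=\lambda_\hb(R_s(0))$ for all $g\in K'$ and $x\in D$.

\begin{thm}\label{thm:local}
Let $U\subset D$ be a compact open subset whose projection to $V_1$ lies in $D_0$. For small $\hb$ and all $g\in K'$, we have
\[ \tr(W(g)\Pi_U)=\lambda_\hb(R_s(0))\int_{D_0}\psi_\hb\big(A_g(a_g(z))\big)\,1_U\big(m_g(a_g(z))\big)\,d_\hb z. \]
\end{thm}
\begin{proof}
Both sides are additive in $U$. It is therefore enough to prove the formula for each standard cell $B=B_1\times B_2\subset U$, with a bound on $\hb$ that is independent of $B$. Let $\delta$ be the radius of $B$. Only points $z\in B_1$ contribute to the integral.

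\underline{Case 1: There is $x\in B$ with $|gx-x|\le\delta$.}\\
Put $j=j_x(g)$. The trace is $\tr(\omega(j)\Pi_B)$, which is computed by Proposition \ref{pro:affine}. We show that the integrands for $j$ and $g$ agree.

For $z\in B_1$, the point $\Phi_g(x)=\Phi_j(x)$ is within $O(\delta)$ of $(z,0)$. Hence $a_g(z)$ and $a_j(z)$ are within $O(\delta)$ of $x$. At such points $g$ and $j$ differ by $O(\delta^2)$. It follows that
\[ a_g(z)-a_j(z)=O(\delta^2),\qquad m_g(a_g(z))-m_j(a_j(z))=O(\delta^2). \]
The second estimate shows that the two indicator functions agree.

By \eqref{eq:dA}, the function $A_g-A_j$ and its first derivative vanish at $x$. Its second derivative at $x$ is $O(|gx-x|)=O(\delta)$. Therefore $A_g(a_g(z))-A_j(a_g(z))=O(\delta^3)$. Again by \eqref{eq:dA}, we have $dA_j=O(\delta)$ within distance $O(\delta)$ of $x$, so that $A_j(a_g(z))-A_j(a_j(z))=O(\delta^3)$. The two phases thus have the same image under $\psi_\hb$.

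\underline{Case 2: $|gx-x|>\delta$ for all $x\in B$.}\\
The trace vanishes by \eqref{eq:vanish}, and we must show that the integral does too. Let $z$ be in the support of the integrand, and put $a=a_g(z)$ and $b=m_g(a)\in B$. Since $b-a=(ga-a)/2$ and $g$ is Lipschitz, we have
\[ \delta<|gb-b|\le C|ga-a|. \]
The vector $ga-a$ lies in $V_1$. So \eqref{eq:dA} shows that the differential of the phase $z\mapsto A_g(a_g(z))$ is $\eta(ga-a,dz)$, which has norm greater than $\delta/C$.

Choose $\epsilon\in|F^\times|$ within a bounded factor of $h^{11/20}$. Since $z\mapsto m_g(a_g(z))$ is Lipschitz, the support of the integrand is a union of balls of radius $\epsilon$. On each of them the phase is affine up to $O(\epsilon^2)$, and $\psi_\hb$ kills this error. The linear term gives a non-trivial character of the ball, because $\epsilon\delta/C>h$. The integral over each ball therefore vanishes.
\end{proof}

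\begin{cor}
There are finitely many compact open sets covering $K$, on each of which the character of $Q_\hb(M)$ is a finite sum of the expressions in Theorem \ref{thm:local}. These sets, the phases, and the domains of integration do not depend on $\hb$, and one bound on $\hb$ works for all of $K$.
\end{cor}
\begin{proof}
Given $s$, cover $M^s$ by finitely many disjoint sets $U$ to which Theorem \ref{thm:local} applies. For $g$ close to $s$, the displacement $|gx-x|$ is bounded below on the complement of their union. The complement then contributes nothing, by \eqref{eq:vanish}. Now use the compactness of $K$.
\end{proof}

\subsection{Clean elements}

\begin{dfn}
An element $s\in K$ is \emph{clean} if $M^s$ is a submanifold and for all $x\in M^s$ we have
\[ T_xM^s=\ker(d_xs-1),\qquad T_xM=T_xM^s\oplus N_x,\quad\text{where }N_x=\operatorname{im}(d_xs-1). \]
\end{dfn}

Elements of finite order are clean, since they can be linearized by averaging. If $s$ is clean, then $N_x$ is the orthogonal complement of $T_xM^s$. So $M^s$ is symplectic, with pieces of possibly different dimensions. At $x\in M^s$, the element $s$ acts on the fiber of $\cP$ by a translation $\sigma_s(x)\in F$. It acts on the fiber of $\cM$ by an element $R_s(x)\in\Mpc(N_x)$, well defined up to conjugacy. Both $\sigma_s(x)$ and $\Theta_\hb(R_s(x))$ are locally constant on $M^s$; for the former this follows from the formula for $d\sigma_s$.

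\begin{thm}\label{thm:index}
Let $s\in K$ be clean. There is a neighborhood of $0$ in $\fk^s=\{Y\in\fk\mid\Ad(s)Y=Y\}$ such that for small $\hb$ and all $Y$ in this neighborhood,
\[ \tr\big(s\exp Y\,|\,Q_\hb(M)\big)=\int_{M^s}\psi_\hb\big(\sigma_s(x)+\mu_Y(x)\big)\,\Theta_\hb(R_s(x))\,d_\hb x. \]
\end{thm}
\begin{proof}
\underline{Step 1: Reduce to the action function of $\exp Y$.}\\
Near a point of $M^s$, choose a chart in which that point is $0$ and $M^s$ is $V_1$, using Fact \ref{fct:darboux}. Then $N_x=V_2$ and $d_0s+e$ is invertible. Moreover $\lambda_\hb(R_s(0))=\Theta_\hb(R_s(0))$. Cover $M^s$ by finitely many disjoint sets $U$ as in Theorem \ref{thm:local}, each lying in such a chart. We take them so small that $\sigma_s$ and $\Theta_\hb(R_s)$ are constant on $U_1:=U\cap V_1$.

Let $g=s\exp Y$ with $Y\in\fk^s$ small. Then $g$ preserves $M^s$ and acts on it as $\exp Y$ does. The restriction of $m_g$ to $U_1$ is $C^1$-close to the identity, so it is a measure-preserving bijection of $U_1$. Its inverse is $z\mapsto a_g(z)$, since $(ga-a)_2=0$ for $a\in V_1$. On $U_1$ we have $A_g=\sigma_s+A_{\exp Y}$. Theorem \ref{thm:local} now gives
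\[ \tr(W(g)\Pi_U)=\Theta_\hb(R_s)\,\psi_\hb(\sigma_s)\int_{U_1}\psi_\hb(A_{\exp Y}(x))\,d_\hb x. \]
It remains to find a measure-preserving bijection $\phi_Y$ of $U_1$ such that $A_{\exp Y}=\mu_Y\circ\phi_Y$. From now on we work inside $V_1$, to which $Y_M$ is tangent.

\underline{Step 2: Compare the action function with the moment map.}\\
Put $x_t=\exp(tY)x$. For small $Y$, the expressions below are power series in $t$ that converge on a large disc, and $\int$ denotes termwise integration. The definition of $\mu$ gives
\[ \tfrac{d}{dt}\sigma_{\exp tY}(x)=\mu_Y(x_t)+\tfrac12\eta(x_t,\dot x_t). \]
Since $\mu_Y(x_t)=\mu_Y(x)$, it follows that
\[ A_{\exp Y}(x)=\mu_Y(x)+\tfrac12\int_0^1\eta(x_t-x,\dot x_t)\,dt. \]
Put $v=Y_M(x)$. Then $\dot x_t=d_x(\exp tY)v$ and $x_t-x=\int_0^td_x(\exp uY)v\,du$. Hence
\[ A_{\exp Y}(x)=\mu_Y(x)+\beta_{Y,x}(v,v) \]
for a symmetric bilinear form $\beta_{Y,x}$ that is analytic in $(Y,x)$. We have $\beta_{0,x}=0$, because $\eta(tv,v)=0$.

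\underline{Step 3: Change variables.}\\
We use a device of Tougeron \cite{To}. For small $\xi$, Taylor's formula gives
\[ \mu_Y(x+\xi)=\mu_Y(x)+\eta(v,\xi)+\gamma_{Y,x,\xi}(\xi,\xi), \]
where the bilinear form $\gamma_{Y,x,\xi}$ is analytic in $(Y,x,\xi)$ and linear in $Y$. Consider the following equation of bilinear forms, in the unknown $T\in\operatorname{End}(V_1)$:
\[ \eta(-,T-)+\gamma_{Y,x,Tv}(T-,T-)=\beta_{Y,x}. \]
At $Y=0$ it has the solution $T=0$, and the derivative of the left-hand side in $T$ is invertible there. The implicit function theorem gives a solution $T(Y,x)$ that is analytic for small $Y$ and satisfies $T(0,x)=0$.

Put $\phi_Y(x)=x+T(Y,x)Y_M(x)$. Evaluating the equation at $(v,v)$ shows that $\mu_Y\circ\phi_Y=A_{\exp Y}$. For small $Y$, the map $\phi_Y$ is $C^1$-close to the identity, so it is a measure-preserving bijection of $U_1$.
\end{proof}

For a lattice $\fk_0\subset\fk$, put $\fk_0^\perp=\{\xi\in\fk^*\mid\psi_\hb(\langle\xi,\fk_0\rangle)=1\}$. This lattice shrinks to $0$ with $\hb$. We call $\fk_0$ \emph{small} if it is a sufficiently small multiple of a fixed $K$-stable lattice. In that case $\exp$ is a measure-preserving bijection of $\fk_0$ onto an open normal subgroup $K_0$.

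\begin{cor}\label{cor:kirillov}
Let $\fk_0$ be a small lattice. For small $\hb$ and all $Y\in\fk_0$, we have
\[ \tr\big(\exp Y\,|\,Q_\hb(M)\big)=\int_M\psi_\hb(\mu_Y(x))\,d_\hb x. \]
Consequently $\dim Q_\hb(M)^{K_0}=\vol_\hb(\mu^{-1}(\fk_0^\perp))$, with no regularity assumption on $\mu$.
\end{cor}
\begin{proof}
Take $s=1$ in Theorem \ref{thm:index}, and average over $\fk_0$.
\end{proof}

\section{Quantization commutes with reduction}\label{sec:red}

In this section we fix the class of $\hb$ modulo squares. Let $L$ be a compact $F$-analytic group, let $K\subset L$ be a closed normal Lie subgroup, and let $M$ be a quantizable $L$-space. Let $\mu:M\to\fk^*$ be the moment map for $K$, and put $Z=\mu^{-1}(0)$.

We assume that $K$ acts freely on $Z$. Then $\mu$ is a submersion along $Z$, and $Z$ is an $L$-stable coisotropic submanifold whose null space at $x$ is $\fk\cdot x$. The quotient $\bar M=Z/K$ is a symplectic manifold with an action of $L/K$.

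\subsection{The reduced space}\label{sub:reduced}

The form $\alpha$ vanishes along the $K$-orbits in $\cP|_Z$. It therefore descends to a connection on $\bar\cP=\cP|_Z/K$.

Write $V=V_1\oplus V_2$ with $\dim V_2=2\dim K$, and let $I\subset V_2$ be a Lagrangian subspace spanned by basis vectors. Fix Haar measures on $I$ and $\fk$ that give volume $1$ to some lattices. We call a symplectic frame $V\to T_xM$ at $x\in Z$ \emph{adapted} if it carries $I$ onto $\fk\cdot x$ compatibly with these measures. The compact group $L$ preserves the measure on $\fk$, so it preserves the set of adapted frames.

Fact \ref{fct:coinv} provides a subgroup $J_I\subset J(V)$, a homomorphism $J_I\to J(V_1)$ written $j\mapsto\bar j$, and a surjection $\res:\cH\to\cH_1$ such that
\begin{equation}\label{eq:res}
\res\circ\,\omega(j)=\omega(\bar j)\circ\res\qquad\text{for }j\in J_I.
\end{equation}
The part of $\cM$ that lies over adapted frames is a principal bundle under $J_I\cap\Mpc(V)$. We push it out along $R\mapsto\bar R$ and divide by $K$. The result is a metaplectic structure $\bar\cM$ on $\bar M$. With these structures, $\bar M$ is a quantizable $L/K$-space.

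By Fact \ref{fct:darboux}, every point of $Z$ has a chart in which $Z$ is $V_1\oplus I$. After a linear change and shrinking, the coordinate frames along $Z$ are adapted. Let $U=U_1\times U_2$ be a sufficiently small ball about the point. The projection $Z\cap U\to\bar M$ is constant in the direction of $I$, and it identifies $U_1$ with an open subset of $\bar M$.

The trivializations given by the chart descend to $U_1$. To see this, suppose that $g\in K$ carries a point $x\in Z\cap U$ into $U$. Then $g$ is close to $1$. We have $\sigma_g(x)=0$, since the $K$-orbits are horizontal and $\alpha=dt$ in the direction of $I$ along $Z$. We also have $\overline{R_g(x)}=1$, since this element is close to $1$ and lifts the identity. Thus we obtain a chart on $U_1\subset\bar M$. We call such a chart on $U$ \emph{adapted}.

Let $g\in L$ have image $\bar g\in L/K$, and let $x\in Z$ have image $\bar x\in\bar M$. In adapted charts around $x$ and $gx$, the definitions of $\bar\cP$ and $\bar\cM$ give
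\begin{equation}\label{eq:jbar}
j_x(g)\in J_I\qquad\text{and}\qquad\overline{j_x(g)}=j_{\bar x}(\bar g).
\end{equation}

\subsection{The reduction theorem}

\begin{thm}\label{thm:reduction}
For small $\hb$, there is an isomorphism of representations of $L/K$
\[ Q_\hb(M)^K\cong Q_\hb(\bar M). \]
\end{thm}
\begin{proof}
\underline{Step 1: The effect of $\res$ on a cell.}\\
Let $B=B_1\times B_2$ be a cell of radius $\delta$ in $V$. We claim that $\res(\cH(B))$ equals $\cH_1(B_1)$ if $B$ meets $V_1\oplus I$, and is zero otherwise.

We have $\res=1\otimes\ell$, where $\ell\neq0$ is a $\rho(I)$-invariant functional on $\cH_2$. The group $I\cap\Lambda_{h/\delta}$ acts on $\cH_2(B_2)$ by a character, which is trivial exactly when $B_2$ meets $I$. So $\ell$ vanishes on $\cH_2(B_2)$ if $B_2$ does not meet $I$. The cells of radius $\delta$ that meet $I$ are permuted transitively by $I$. Since $\ell\ne0$, it is non-zero on each of them. This proves the claim.

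\underline{Step 2: An equivariant surjection.}\\
Cover $Z$ by finitely many disjoint balls $U^i=U^i_1\times U^i_2$ in adapted charts, each of which meets $Z$. Define $r:Q_\hb(M)\to Q_\hb(\bar M)$ as follows. On $Q_\hb(U^i)$ it is the composition
\[ \cH(U^i)\xrightarrow{\ \res\ }\cH_1(U^i_1)\subset Q_\hb(\bar M), \]
and on the subspace attached to the complement of $\bigcup U^i$ it is zero. The sets $U_1^i$ cover $\bar M$, so $r$ is surjective by Step 1.

Let $g\in L$ and let $B$ be a standard cell in $M$. We check that $rW(g)=W(\bar g)r$ on $\cH(B)$. If $B$ does not meet $Z$, then neither does $gB$, and both sides vanish by Step 1. Otherwise choose $x\in B\cap Z$. For small $\hb$, the set $gB$ lies in a single $U^i$. By \eqref{eq:W}, \eqref{eq:res} and \eqref{eq:jbar}, we have on $\cH(B)$
\[ rW(g)=\res\circ\,\omega(j_x(g))=\omega(j_{\bar x}(\bar g))\circ\res=W(\bar g)\,r. \]
The last equality holds because $\res(\cH(B))=\cH_1(B_1)$ and $B_1$ is a cell containing $\bar x$.

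Thus $r$ is $L$-equivariant. Since $K$ is compact and acts trivially on the target, $r$ restricts to a surjection $Q_\hb(M)^K\to Q_\hb(\bar M)$.

\underline{Step 3: Comparison of dimensions.}\\
Choose a $K$-stable compact open neighborhood $M'$ of $Z$ on which $K$ acts freely, and then a small lattice $\fk_0$. The moment map is bounded away from $0$ on $M\smallsetminus M'$. By Corollary \ref{cor:kirillov}, this part of $M$ contributes no invariants.

The compact set $K\smallsetminus K_0$ has no fixed points on $M'$. By \eqref{eq:vanish}, the character of $Q_\hb(M')$ vanishes on it. Averaging the character over $K$ and using Corollary \ref{cor:kirillov}, we obtain
\[ \dim Q_\hb(M)^K=\frac{\vol(\fk_0)}{\vol(K)}\,\vol_\hb(\mu^{-1}(\fk_0^\perp)). \]
Give $\fk^*$ the measure $d\xi$ that is dual under $\psi_\hb$ to the measure on $\fk$, so that $\vol(\fk_0)\vol(\fk_0^\perp)=1$. Since $\mu$ is a submersion along $Z$, the volume of its fibers for the measure $d_\hb x/d\xi$ is constant near $0$. For small $\hb$, the right-hand side is therefore $\vol(Z)/\vol(K)$.

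In an adapted frame, one sees that $d_\hb x/d\xi$ on $Z$ is the product of the Haar measure along the $K$-orbits and the measure $d_\hb\bar x$ on $\bar M$. Hence
\[ \dim Q_\hb(M)^K=\vol_\hb(\bar M)=\dim Q_\hb(\bar M), \]
and the surjection of Step 2 is an isomorphism.
\end{proof}

\begin{cor}\label{cor:RR}
Let $M$ be a quantizable $K$-space such that $0$ is a regular value of $\mu$. Choose an open normal torsion-free subgroup $K_1\subset K$, and put $\Gamma=K/K_1$ and $\bar M=\mu^{-1}(0)/K_1$. For small $\hb$, we have
\[ \dim Q_\hb(M)^K=\frac1{|\Gamma|}\sum_{s\in\Gamma}\int_{\bar M^s}\Theta_\hb(R_s(x))\,d_\hb x. \]
On each square class of $\hb$, this is a polynomial in $|\hb|^{-1}$ of degree at most $\frac12\dim\bar M$.
\end{cor}
\begin{proof}
The stabilizers of points of $\mu^{-1}(0)$ are compact and have trivial Lie algebra, so they are finite. Hence $K_1$ acts freely on $\mu^{-1}(0)$. Theorem \ref{thm:reduction} gives $Q_\hb(M)^K\cong Q_\hb(\bar M)^\Gamma$.

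Now apply Theorem \ref{thm:index} to each $s\in\Gamma$. We have $\sigma_s=0$ on $\bar M^s$, because $s$ has finite order and $F$ is torsion-free. On a square class, $\Theta_\hb$ and $\bar\cM$ do not depend on $\hb$. On a piece of $\bar M^s$ of dimension $2m$, the measure $d_\hb x$ is a fixed measure times $|\hb|^{-m}$. This gives the last claim.
\end{proof}

\section{Supercuspidal representations}\label{sec:sc}

\subsection{The input for the construction}

Let $G$ be a connected semi-simple $F$-group and let $S\subset G$ be an elliptic maximal torus. Neither is assumed to split over a tame extension. Let $X\in\fs^*\subset\fg^*$ be regular. Its orbit is $G(F)/S(F)$, with tangent space $V=\fg/\fs$ and symplectic form $\eta=X\circ[-,-]$.

Since $S(F)$ is compact, the logarithm is a homomorphism $S(F)\to\fs$. Let $\cP=G(F)\times^{S(F)}F$, where $s\in S(F)$ acts on $F$ by adding $\langle X,\log s\rangle$. We give it the connection $\alpha=dt+\langle X,g^{-1}dg\rangle$. Then $d\alpha=-\eta$, and the moment map is the inclusion of the orbit into $\fg^*$.

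An equivariant metaplectic structure on the orbit is the same as a continuous lift $S(F)\to\Mpc(V)$ of the adjoint action. Let $\tilde S$ be the pull-back of $\Mp(V)$ to $S(F)$. It is a profinite abelian double cover by Fact \ref{fct:weil}(4), so it has genuine smooth characters. The lifts in question are exactly the maps $s\mapsto\chi(\tilde s)\tilde s$, where $\chi$ is such a character and $\tilde s$ lies over $s$. We fix $\chi$ and define the genuine character
\[ \theta_\hb(\tilde s)=\chi(\tilde s)\,\psi_\hb(\langle X,\log s\rangle). \]

Let $K\subset G(F)$ be a compact open subgroup containing $S(F)$, and let $M=K\cdot X$. The orbit is the disjoint union of the translates of $M$, so we define its quantization as
\[ \pi_\hb=\cind_K^{G(F)}Q_\hb(M). \]

\subsection{Irreducibility and the character}

\begin{thm}\label{thm:sc}
\begin{enumerate}
\item For small $\hb$, the representation $\pi_\hb$ is irreducible and supercuspidal. Its formal degree is $\vol(S(F))^{-1}$, if the Haar measures on $G(F)$ and $S(F)$ have quotient $d_\hb x$.
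\item Let $\gamma\in G(F)$ be regular elliptic. For small $\hb$, depending on $\gamma$, the character of $\pi_\hb$ at $\gamma$ is
\[ \sum_{\substack{g\in G(F)/S(F)\\ g^{-1}\gamma g\in S(F)}}[\theta_\hb\cdot\Theta_\hb](g^{-1}\gamma g). \]
Here the product of the two genuine functions is viewed as a function on the regular elements of $S(F)$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) Put $\tau=Q_\hb(M)$. We first show that $\tau$ is irreducible. Choose a small lattice $\fk_0\subset\fg$, and let $\Lambda$ be its image in $V$. Every $K_0$-orbit in $M$ has volume $\vol_\hb(\Lambda)$. Let $N$ be the number of these orbits. By Corollary \ref{cor:kirillov},
\[ \dim\operatorname{End}_{K_0}(\tau)=\vol_\hb\{(\xi,\xi')\in M\times M\mid\xi-\xi'\in\fk_0^\perp\}=\vol_\hb(M)\cdot\vol_\hb\big(M\cap(X+\fk_0^\perp)\big). \]
For small $\hb$, the last factor is the volume of $T_XM\cap\fk_0^\perp$. This lattice is the dual of $\Lambda$ under $\psi_\hb\circ\eta$, so its volume is $\vol_\hb(\Lambda)^{-1}$. The dimension is therefore $N$. On the other hand, $\tau|_{K_0}$ is the direct sum of the $N$ non-zero representations attached to the $K_0$-orbits. These must then be irreducible and pairwise inequivalent. Since $K$ permutes them transitively, $\tau$ is irreducible.

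We now show that only elements of $K$ intertwine $\tau$, by an argument going back to Howe \cite{Ho2}. Choose $t\in F$ with $|t|$ within a bounded factor of $h^{3/5}$, and put $\fk_1=t\fk_0$. By the Campbell--Hausdorff formula, the functions $\exp Y\mapsto\psi_\hb(\langle\xi,Y\rangle)$ with $\xi\in M$ are characters of $\exp\fk_1$. By Corollary \ref{cor:kirillov}, the restriction of $\tau$ to $\exp\fk_1$ is a sum of these characters.

Suppose that $g$ intertwines $\tau$. Then there are $\xi,\xi'\in M$ such that $\xi-g\xi'$ lies in
\[ (\fk_1\cap\Ad(g)\fk_1)^\perp=\fk_1^\perp+g\fk_1^\perp. \]
So $g$ carries an element of $M+\fk_1^\perp$ to another such element. The lattice $\fk_1^\perp$ shrinks to $0$ with $\hb$, and the action map $K\times\fs^*\to\fg^*$ is a submersion at $(1,X)$. Hence both elements are $K$-conjugate to elements of $\fs^*$ close to $X$. Some $g'\in KgK$ therefore carries one element of $\fs^*$ close to $X$ to another. Since $X$ is regular, $g'$ normalizes $S$ and its image in the Weyl group is trivial. Thus $g'\in S(F)$ and $g\in K$.

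The standard criterion for compact induction (see \cite{Bu}) now shows that $\pi_\hb$ is irreducible and supercuspidal. Its formal degree is $\dim\tau/\vol(K)=\vol_\hb(K/S(F))/\vol(K)$, as claimed.

(2) Since $\gamma$ is regular elliptic, only finitely many $g\in G(F)/K$ satisfy $g^{-1}\gamma g\in K$. The character of $\pi_\hb$ at $\gamma$ is the sum of $\tr\tau(g^{-1}\gamma g)$ over these $g$. By regularity, each $g^{-1}\gamma g$ is clean with isolated fixed points on $M$. Theorem \ref{thm:index} turns the sum into a sum over the fixed points of $\gamma$ on $G(F)/S(F)$. The point $gS(F)$ is fixed when $s=g^{-1}\gamma g$ lies in $S(F)$, and it then contributes $\psi_\hb(\langle X,\log s\rangle)\,\chi(\tilde s)\,\Theta_\hb(\tilde s)$.
\end{proof}

\begin{rem}
By Remark \ref{rem:thomas}, each term in (2) is a genuine character, times a Weil index, times the usual factor $|\det(\Ad(s)-1\,|\,\fg/\fs)|^{-1/2}$. This is the shape of the formula at shallow elements in \cite[\S4.6]{FK}. In that paper the genuine lift is written down explicitly on the cover of \cite{Ka}, for the symplectic space over the residue field. Here the cover and the Weil index come from the metaplectic structure and from the local term of the index theorem. We have not compared the two labelings of the representations by genuine characters.
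\end{rem}

\appendix

\section{Review of standard results}\label{app}

\subsection{The Weil representation}

We refer to \cite[Chapter 2]{MVW} for the following two facts, and to \cite{Th} and \cite{GJ} for the Weyl calculus. If $V=0$, we interpret $\Mpc(V)$ as $\mathrm U(1)$.

\begin{fct}\label{fct:weil}
The representation $\omega$ is smooth and preserves a scalar product, and $\mathrm U(1)$ acts on it by scalars.
\begin{enumerate}
\item The map $\Op$ is a bijection from $C_c^\infty(V)$ onto the space $\cH\otimes\cH^\vee$ of smooth operators of finite rank. We have
\[ \tr(\Op(b)\rho(w))=\int_Vb(x)\psi_\hb(\eta(w,x))\,d_\hb x,\qquad\omega(j)\Op(b)\omega(j)^{-1}=\Op(b\circ j^{-1}). \]
\item For $V=V_1\oplus V_2$ there is a natural continuous homomorphism $J(V_1)\times J(V_2)\to J(V)$. Under it, $\cH$ becomes the tensor product $\cH_1\otimes\cH_2$ of the representations attached to $V_1$ and $V_2$.
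\item For $a\in F^\times$, the automorphism $(v,t)R\mapsto(av,a^2t)R$ of $J(V)$ identifies the representations $\omega$ attached to $\hb$ and to $a^2\hb$.
\item Lifts to $\Mp(V)$ of commuting elements of $\Sp(V)$ commute.
\end{enumerate}
\end{fct}

Let $V=V_1\oplus V_2$ and let $I\subset V_2$ be a Lagrangian subspace. Let $J_I\subset J(V)$ be the subgroup of elements $(w,t)R$ such that $w\in V_1\oplus I$ and the linear part $k$ satisfies $kI=I$ and $|\det(k|I)|=1$.

\begin{fct}\label{fct:coinv}
Up to a scalar, there is a unique non-zero $\rho(I)$-invariant functional $\ell$ on $\cH_2$. Put $\res=1\otimes\ell:\cH\to\cH_1$. There is a continuous homomorphism $J_I\to J(V_1)$, $j\mapsto\bar j$, such that $\res\circ\,\omega(j)=\omega(\bar j)\circ\res$. It sends $(w,t)$ to $(w_1,t)$. It sends $R$ to an element of $\Mpc(V_1)$ that lifts the automorphism of $I^\perp/I=V_1$ induced by $k$. It depends only on the square class of $\hb$.
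\end{fct}

This is read off from the mixed model of $\omega$ attached to $I$, in which $\res$ is evaluation at the origin. The condition on the determinant removes the factor $|\det|^{1/2}$ from the action of the Levi subgroup.

\subsection{Local normal forms}

\begin{fct}\label{fct:darboux}
Let $M$ be a symplectic $F$-analytic manifold. Closed analytic forms on $M$ are locally exact. Every point has a neighborhood that is symplectomorphic to an open subset of $V$. If the point lies on a symplectic, resp.\ coisotropic, submanifold, then the symplectomorphism can be chosen to carry this submanifold locally to $V_1$, resp.\ to $V_1\oplus I$.
\end{fct}

Darboux's theorem over $\mathbb Q_p$ is \cite[Theorem B]{CP1}. The classical proofs of all these statements, as in \cite[\S\S21.1--21.2]{Hor}, use only termwise integration, the implicit function theorem, and the local integration of commuting vector fields. These tools are available for analytic manifolds over any complete valued field of characteristic zero. We refer to \cite{Se} for this setting, and for the facts about $F$-analytic groups used above.

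\end{document}
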